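\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\Var}{\operatorname{Var}}

\title{Optimal order prediction-correction methods for evolution equations with maximal monotone operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For the equation $u'+Au\ni f$ with a general maximal monotone operator in a Hilbert space and initial data in its domain, the Crandall--Liggett estimate gives convergence of order $1/2$ in the time step. We show that the optimal order for this class of problems is one. It is attained by a two-stage Runge--Kutta scheme with quasi-periodic coefficients, with an absolute error constant and uniformly for all times. The scheme can be carried out by linear prediction steps and resolvent (projection) correction steps. With $m$ resolvent evaluations its error is $O(\ln m/m)$, and no deterministic algorithm achieves $o(1/m)$. We also prove that algebraically stable, coercive Runge--Kutta methods whose stability function has order $p$ converge with the sharp order $p/(p+1)$, as they do for linear semigroups, and that BDF2 converges with order $2/3$. No regularity of the operator or of the solution is assumed.
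\end{abstract}

\section{Introduction}
This paper concerns the time discretization of the evolution problem
\begin{equation}\label{PDE}
u'(t)+Au(t)\ni f(t),\quad t>0,\qquad u(0)=u_0,
\end{equation}
where $H$ is a real Hilbert space with inner product $\langle\cdot,\cdot\rangle$ and norm $\|\cdot\|$, and $A$ is a maximal monotone operator in $H$. That is, $A$ is possibly nonlinear and multivalued,
\begin{equation}\label{eq:mono}
\langle w-\tilde w,v-\tilde v\rangle\ge0\qquad\text{whenever } v\in Aw,\ \tilde v\in A\tilde w,
\end{equation}
and the resolvent $(I+\lambda A)^{-1}$ is defined on all of $H$ for $\lambda>0$. Our standing assumption on the data is
\begin{equation*}
\text{(A)}\qquad u_0\in\dom A,\quad v_0\in Au_0,\quad f:[0,\infty)\to H\text{ is right continuous with } \Var f<\infty .
\end{equation*}
A source given on $[0,T]$ is continued by a constant. Under (A), problem \eqref{PDE} has a unique Lipschitz solution, which satisfies the inclusion almost everywhere, and \cite[Proposition 3.3]{Brezis}
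\begin{equation}\label{eq:M}
\|u'(t)\|\le M:=\|f(0)-v_0\|+\Var f\qquad\text{for a.e. }t>0 .
\end{equation}
In general $u'$ has jumps. For $f=0$ the solution operators extend to a semigroup of nonexpansive maps $S(t)$ on the closed convex set $\overline{\dom A}$ \cite{Komura,Brezis}.

Problem \eqref{PDE} covers convex gradient flows, and also many models without any smoothing effect, such as waves with dry friction, models of plasticity \cite{DL}, and the $L^2$ formulation of scalar conservation laws \cite{Brenier}. A typical operator is $A=L+N_K$, where $L$ is linear and skew and $N_K$ is the normal cone of a closed convex set $K$. The resolvent of $N_K$ is the projection onto $K$.

On the numerical side, the basic result is the estimate of Crandall and Liggett \cite{CL} for the backward Euler scheme with step $\tau$,
\begin{equation}\label{eq:CL}
\|S(n\tau)u_0-(I+\tau A)^{-n}u_0\|\le CM\tau\sqrt n ,
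\end{equation}
see also \cite{Kobayashi,NS}. On a fixed time interval this is order $1/2$, which is sharp for that scheme. Order one is known under additional structure, notably when $A$ is a subdifferential \cite{Baiocchi,Rulla,NSV}. For Runge--Kutta and multistep methods there are error bounds involving higher derivatives of $u$ \cite{Hansen1,Hansen2}, and convergence theorems without a rate \cite{Emmrich,ET}. For BDF2 applied to metric gradient flows, order $1/2$ is proved in \cite{MP}. To our knowledge, no scheme has been shown to converge with an order above $1/2$ for general maximal monotone operators.

Much more is known for linear $A$. The theory begun by Hersh and Kato \cite{HK} and Brenner and Thom\'ee \cite{BT} shows that, in Hilbert space, an A-stable rational approximation of order $p$ converges on $\dom A$ with the sharp order $p/(p+1)$; see \cite{GT}. For contraction semigroups, Pad\'e approximants of growing degree $n$ give the error $O(t/n)$ at time $t$ \cite{ER}. The fractional orders extend to semilinear equations with smooth nonlinearities \cite{WE}. These proofs use a functional calculus for the linear operator, which has no counterpart for \eqref{PDE}. This leaves the question whether the exponent $1/2$ is a barrier for nonlinear problems and, if not, what the best exponent is.

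Our starting point is the analysis by Tong and Cai \cite{TC} of a projection method for the Poisson--Nernst--Planck equations; related corrections appear in \cite{LYZ,CS}. They follow a linear step by the $L^2$ projection onto the nonnegative grid functions of given mass. The error is measured against a \emph{biased} copy of the exact solution, modified so that it lies in the constraint set. The projection then cannot increase the error, and its Lagrange multipliers never have to be estimated. In \cite{TC} the exact solution is smooth and the constraint exerts no force on it. In \eqref{PDE} the force $f-u'$ is nonzero and rough. We therefore bias the solution and the force together, by averaging them in time against positive kernels. The kernels are built from the stability functions of the scheme, so that the biased solution satisfies the linear relations of the scheme exactly. It is monotonically related to the graph of $A$ up to a defect, and the sum of all defects is quadratic in the width of the kernels.

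This answers the question above. A two-stage scheme has error at most $CM\tau$ at all times (Theorem \ref{thm:main}), and order one cannot be improved (Theorem \ref{thm:lower}). For the classical algebraically stable methods, $\sqrt n$ in \eqref{eq:CL} is replaced by $n^{1/(p+1)}$ (Theorem \ref{thm:fixed}).

Several ingredients are classical. Comparison with a mollified solution goes back to Kuznetsov \cite{Kuznetsov} and, for Bellman equations, to Krylov \cite{Krylov}. The identity behind Lemma \ref{lem:mono} is the transportation formula for enlargements of monotone operators \cite{BSS}. We also use algebraic stability \cite{BB,Crouzeix} and the Peaceman--Rachford iteration \cite{LM}.

Section \ref{sec:scheme} constructs the scheme, and section \ref{sec:error} proves the error estimates. BDF2 and rougher data are treated in section \ref{sec:other}. Section \ref{sec:example} shows that the orders are sharp, and section \ref{sec:conclusion} concludes.

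\section{Runge--Kutta scheme with resolvent correction}\label{sec:scheme}

\subsection{Runge--Kutta discretization}
Fix $\tau>0$ and put $t_n=n\tau$, $f^n=f(t_n)$. For $\xi\in H^s$ we write $\|\xi\|^2=\sum_i\|\xi_i\|^2$. Real $s\times s$ matrices act on the index $i$, $|\cdot|$ is the Euclidean or spectral norm, and $\one=(1,\dots,1)^T$. Inequalities for quadratic forms on $\R^s$ carry over to $H^s$ by expansion in an orthonormal basis. We consider $s$-stage methods whose coefficients $a^n\in\R^{s\times s}$, $b^n\in\R^s$ may depend on the step: $y^0=u_0$ and
\begin{equation}\label{eq:RK}
Y^n=\one y^n+\tau a^nF^n,\qquad F_i^n\in f^n-AY_i^n\ \ (1\le i\le s),\qquad y^{n+1}=y^n+\tau (b^n)^TF^n .
\end{equation}
The weights of a single step need not sum to one. The stability functions, and their accumulated deviation from the exponential, are
\begin{equation}\label{eq:G}
R_n(z)=1+z(b^n)^T(I-za^n)^{-1}\one,\qquad G_n(z)=e^{-nz}\prod_{k=0}^{n-1}R_k(z).
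\end{equation}
We say that the method satisfies (B), with a constant $\Gamma\ge1$, if the following holds for every $n$.
\begin{itemize}
\item[(B1)] $b_i^n\ge0$, and the matrix $\mu^n_{ij}=b^n_ia^n_{ij}+b^n_ja^n_{ji}-b^n_ib^n_j$ is positive semidefinite.
\item[(B2)] $|a^n|\le\Gamma$ and $|(a^n)^{-1}|\le\Gamma$. There are $\alpha_n\in(0,1]$ and a diagonal matrix $D_n$ with $I\le D_n\le\Gamma I$ such that $b_i^n\le\Gamma\alpha_n$ and $\xi^TD_n(a^n)^{-1}\xi\ge\alpha_n|\xi|^2$ for all $\xi\in\R^s$.
\end{itemize}
For fixed coefficients, (B1) is algebraic stability and (B2) is the usual coercivity condition for solvability of the stage equations. Both hold for the Gauss, Radau IA and Radau IIA methods, and for algebraically stable diagonally implicit methods with positive diagonal \cite[Sections IV.12 and IV.14]{HW}.

\begin{lemma}[\cite{BB,Crouzeix}]\label{lem:alg}
Assume (B1). If $E=\one e+\tau a^n\Delta$ with $e\in H$ and $\Delta\in H^s$, then
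\[
\|e+\tau(b^n)^T\Delta\|^2\le\|e\|^2+2\tau\sum_ib_i^n\langle E_i,\Delta_i\rangle .
\]
In particular, the step $y^n\mapsto y^{n+1}$ of \eqref{eq:RK} is nonexpansive.
\end{lemma}
\begin{proof}
Expand the square and insert $e=E_i-\tau\sum_ja^n_{ij}\Delta_j$ in $\langle e,\Delta_i\rangle$. The right side exceeds the left side by $\tau^2\sum_{ij}\mu_{ij}^n\langle\Delta_i,\Delta_j\rangle\ge0$. For the difference of two solutions of \eqref{eq:RK}, $\langle E_i,\Delta_i\rangle\le0$ by \eqref{eq:mono}.
\end{proof}

\subsection{A two-stage method with prediction and correction}
Let $x_n\in(0,1)$ be the fractional part of $(n+1)\sqrt2$, and set
\begin{equation}\label{eq:coef}
c_n=2\sqrt{x_n(1-x_n)}\in(0,1],\qquad
a^n=\frac1\pi\begin{pmatrix}c_n&c_n-1\\c_n+1&c_n\end{pmatrix},\qquad
b^n=\frac{2c_n}\pi\begin{pmatrix}1\\1\end{pmatrix}.
\end{equation}
After elimination of $F^n$, \eqref{eq:RK} reads
\begin{equation}\label{eq:QP}
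\begin{aligned}
c_nY_1^n+(1-c_n)Y_2^n-y^n&\in\tfrac\tau\pi\,(f^n-AY_1^n),\\
-(1+c_n)Y_1^n+c_nY_2^n+y^n&\in\tfrac\tau\pi\,(f^n-AY_2^n),\\
y^{n+1}&=y^n+2c_n(Y_2^n-Y_1^n).
\end{aligned}
\end{equation}
We call \eqref{eq:QP} the {\bf quasi-periodic Runge--Kutta} ({\bf QPRK}) scheme. Each step belongs to the classical family of symplectic two-stage methods, and $c_n=\sqrt3/2$ would give a Gauss step. The sequence $c_n$ is chosen so that the phase errors of all orders cancel over time.

The stages can be computed by alternating linear steps and corrections. Write
\begin{equation}\label{eq:split}
A=L+B,\qquad B\text{ maximal monotone},\qquad L\text{ linear and monotone},\quad \tau\|L\|\le1,
\end{equation}
and let $J=(I+\tau B)^{-1}$. The choice $L=0$, $B=A$ is always allowed. Operators on $H$ act on $H^s$ componentwise. For any method satisfying (B), the stage equations with starting value $y$ are
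\begin{equation}\label{eq:stage}
QY+\tau BY\ni q,\qquad Q=(a^n)^{-1}+\tau L,\qquad q=(a^n)^{-1}\one y+\tau\one f^n .
\end{equation}
Start from $X^{(0)}=\one\big(y+\tau(f^n-Ly)\big)$ and $Y^{(0)}=JX^{(0)}$, and repeat Steps 1 and 2 for $l=0,1,\dots$

\textbf{Step 1} (prediction): solve the linear equation
\begin{equation}\label{eq:pred}
(I+Q)\tilde Y=q+2Y^{(l)}-X^{(l)} .
\end{equation}

\textbf{Step 2} (correction): set
\begin{equation}\label{eq:corr}
X^{(l+1)}=X^{(l)}+2(\tilde Y-Y^{(l)}),\qquad Y^{(l+1)}=JX^{(l+1)} .
\end{equation}

\textbf{Step 3} (update): for the coefficients \eqref{eq:coef} and $y=\bar y^n$, stop after $l_n$ sweeps and put
\begin{equation}\label{eq:upd}
\bar y^{n+1}=\bar y^n+2c_n\big(Y_2^{(l_n)}-Y_1^{(l_n)}\big),\qquad l_n=\Big\lceil\frac{3\ln(n+2)}{\beta c_n}\Big\rceil .
\end{equation}
Here $\bar y^0=u_0$, and $\beta$ is the constant of Lemma \ref{lem:solve} for $\Gamma=8$. We refer to \eqref{eq:pred}--\eqref{eq:upd} as {\bf QPRKP}.

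\begin{remark}
If $L=0$, Step 1 only inverts a real $2\times2$ matrix. If $B=N_K$, Step 2 is the projection onto $K$, and for nonnegative grid functions of given mass it is the correction used in \cite{TC}. For a discretized transport operator $L$, the bound in \eqref{eq:split} is a CFL condition. QPRK itself has no step size restriction.
\end{remark}

\begin{lemma}\label{lem:solve}
Assume (A), (B) and \eqref{eq:split}, and let $\beta=2\Gamma^{-1}(2+\Gamma^{3/2})^{-2}$. For every $y\in H$, \eqref{eq:stage} has a unique solution $Y$, and
\[
\|Y^{(l)}-Y\|\le C\alpha_n^{-1}e^{-\beta\alpha_nl}\big(\|y-u_0\|+\tau M\big),\qquad C=C(s,\Gamma).
\]
\end{lemma}
\begin{proof}
Use the inner product $\langle\xi,\zeta\rangle_D=\langle D_n\xi,\zeta\rangle$ on $H^s$. By (B2) and \eqref{eq:split},
\[
\langle Q\xi,\xi\rangle_D\ge\alpha_n\Gamma^{-1}\|\xi\|_D^2,\qquad\|(I+Q)\xi\|_D\le(2+\Gamma^{3/2})\|\xi\|_D .
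\]
Hence $I+Q$ is invertible, $\|(I+Q)^{-1}\|_D\le1$, and
\[
\|(I-Q)\xi\|_D^2=\|(I+Q)\xi\|_D^2-4\langle Q\xi,\xi\rangle_D\le(1-2\beta\alpha_n)\|(I+Q)\xi\|_D^2 .
\]
One sweep is the map
\[
X\mapsto(I-Q)(I+Q)^{-1}(2J-I)X+2(I+Q)^{-1}q .
\]
Since $2J-I$ is nonexpansive in each component, this map is a contraction with factor $1-\beta\alpha_n$. Its fixed points correspond one to one to the solutions of \eqref{eq:stage}, through $Y=JX$ and $X=Y+q-QY$. This gives existence and uniqueness.

Let $X$ be the fixed point. If $(y,f^n)$ is replaced by $(u_0,v_0)$, the solution is $\one u_0$ and the fixed point is $X_*=\one(u_0+\tau(v_0-Lu_0))$. As $\|f^n-v_0\|\le M$, this replacement changes $q$ by at most $C(\|y-u_0\|+\tau M)$. Therefore $\|X-X_*\|\le C\alpha_n^{-1}(\|y-u_0\|+\tau M)$. The same bound holds for $\|X^{(0)}-X_*\|$. The claim follows from the contraction property and the nonexpansiveness of $J$.
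\end{proof}

The next lemma explains the choice \eqref{eq:coef}.

\begin{lemma}\label{lem:QP}
QPRK satisfies (B) with $\Gamma=8$ and $\alpha_n=c_n$. Moreover, $\sum_{n<N}c_n^{-1}\le8N$ for all $N$, and there is an absolute constant $\Gamma_0$ with
\begin{equation}\label{eq:Gbound}
|G_n(z)|\le\Gamma_0\qquad\text{for all }n\ge0\text{ and all complex }|z|\le1 .
\end{equation}
\end{lemma}
\begin{proof}
Write $c=c_n$. Since $a^n+(a^n)^T=\frac{2c}\pi\one\one^T$, we have $\mu^n=0$. Also
\[
(a^n)^{-1}=\pi\begin{pmatrix}c&1-c\\-1-c&c\end{pmatrix},\qquad |a^n|\le\frac{\sqrt6}\pi,\qquad|(a^n)^{-1}|\le\pi\sqrt6<8 .
\]
With $D_n=\operatorname{diag}(1+2c,1)$ and $2c\xi_1\xi_2\le2c^2\xi_1^2+\frac12\xi_2^2$, we get
\[
\xi^TD_n(a^n)^{-1}\xi=\pi c\big((1+2c)\xi_1^2-2c\xi_1\xi_2+\xi_2^2\big)\ge c|\xi|^2 .
\]
This proves (B).

Let $d(x)=\operatorname{dist}(x,\Z)$. If $m\ge1$ and $j$ is the integer nearest to $m\sqrt2$, then $d(m\sqrt2)=|2m^2-j^2|/(m\sqrt2+j)\ge1/(4m)$. So the points $m\sqrt2$, $0\le m\le N$, are $1/(4N)$-separated modulo one. Counting them on both sides of $0$ gives
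\begin{equation}\label{eq:dio}
\sum_{m=1}^Nd(m\sqrt2)^{-\nu}\le2\sum_{j=1}^N\Big(\frac{4N}j\Big)^{\nu}\le
\begin{cases}8N,&\nu=1/2,\\ 8N(1+\ln N),&\nu=1.\end{cases}
\end{equation}
As $c_n\ge d((n+1)\sqrt2)^{1/2}$, the bound for $\sum c_n^{-1}$ follows.

For \eqref{eq:Gbound}, put $w=z/\pi$. The formula $R_n=\det(I-za^n+z\one(b^n)^T)/\det(I-za^n)$ yields
\[
R_n(z)=\frac{1+2c_nw+w^2}{1-2c_nw+w^2}=e^{\varphi(c_n)},\qquad \varphi(c)=\log(1+2cw+w^2)-\log(1-2cw+w^2).
\]
Here $|2cw\pm w^2|\le7/9$, so $\varphi,\varphi',\varphi''$ are bounded on $[0,1]$ by an absolute constant, and $\varphi(0)=0$. From $1-2w\cos\theta+w^2=(1-we^{i\theta})(1-we^{-i\theta})$ we obtain
\[
\varphi(\cos\theta)=4\sum_{k\text{ odd}}\frac{w^k}k\cos k\theta .
\]
Let $\Phi(x)=\varphi(2\sqrt{x(1-x)})$ on $[0,1]$, extended to a continuous $1$-periodic function. Substitute $2x-1=\sin\theta$. Since $\int_{-\pi/2}^{\pi/2}\cos k\theta\cos\theta\,d\theta=0$ for odd $k\ge3$,
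\begin{equation}\label{eq:mean}
\int_0^1\Phi\,dx=\frac12\int_{-\pi/2}^{\pi/2}\varphi(\cos\theta)\cos\theta\,d\theta=\pi w=z .
\end{equation}
We have $|\Phi'|\le Cd^{-1/2}$ and $|\Phi''|\le Cd^{-3/2}$. For $m\ne0$, the $m$-th Fourier coefficient of $\Phi$ is $\Phi_m=(2\pi im)^{-1}\int_0^1\Phi'e^{-2\pi imx}dx$. The part of this integral over $\{d<1/(2|m|)\}$ is $O(|m|^{-1/2})$, and so is the remaining part after one more integration by parts. Thus $|\Phi_m|\le C|m|^{-3/2}$, and the Fourier series converges absolutely. Summing geometric series, and then using \eqref{eq:dio} on dyadic blocks, we find
\[
\Big|\sum_{k=1}^n\Phi(k\sqrt2)-nz\Big|\le\sum_{m\ne0}\frac{|\Phi_m|}{2d(m\sqrt2)}\le C\sum_{j\ge0}2^{-3j/2}\,2^j(j+1)<\infty .
\]
The expression inside the modulus on the left is a logarithm of $G_n(z)$.
\end{proof}

\section{Error estimates}\label{sec:error}

\subsection{Main results}
In both theorems, $H$ and the maximal monotone operator $A$ are arbitrary, and $M$ is defined in \eqref{eq:M}.

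\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that, under (A) and for every $\tau>0$, QPRK satisfies
\[
\sup_{n\ge0}\|u(t_n)-y^n\|\le CM\tau .
\]
Under \eqref{eq:split}, the same bound holds for the QPRKP solution $\bar y^n$. The first $N$ steps of QPRKP use at most $CN\ln(N+1)$ linear predictions and evaluations of $J$.
\end{theorem}

\begin{theorem}\label{thm:fixed}
Consider a method \eqref{eq:RK} with fixed coefficients which satisfies (B), and whose stability function obeys $R(z)=e^z+O(z^{p+1})$ with $p\ge1$. Under (A), for all $\tau>0$ and $n\ge1$,
\[
\|u(t_n)-y^n\|\le CM\tau\,n^{1/(p+1)}=CM\,t_n^{1/(p+1)}\tau^{p/(p+1)},
\]
where $C$ depends only on the coefficients.
\end{theorem}

Both results follow from a criterion that involves only the scalar functions \eqref{eq:G}.

\begin{proposition}\label{prop:transfer}
Assume (A) and (B). Let $0<r\le1/(2\Gamma)$, and suppose that $|G_n(z)|\le\Gamma_0$ for all complex $|z|\le r$ and $0\le n\le N$. Then
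\[
\max_{0\le n\le N}\|u(t_n)-y^n\|\le CM\tau/r,\qquad C=C(s,\Gamma,\Gamma_0).
\]
\end{proposition}

\subsection{The biased solution}
For $t<0$ set $u(t)=u_0$ and $f(t)=v_0$, and let $v=f-u'$ on $\R$. Then $v$ is essentially bounded and
\begin{equation}\label{eq:ext}
v(t)\in Au(t)\ \text{ for a.e. }t\in\R,\qquad\|u'\|_{L^\infty(\R;H)}\le M,\qquad\Var(f;\R)=M .
\end{equation}
We average with the following kernel, which is constructed in the Appendix.

\begin{lemma}\label{lem:rho}
There is a smooth probability density $\rho$ on $\R$ such that $0<\rho(\sigma)\le C(1+\sigma^2)^{-2}$ and $|\rho^{(k)}|\le\rho$ for all $k\ge0$.
\end{lemma}

Let $\delta\in(0,1]$ be a parameter, and put $\varepsilon=\tau/\delta\ge\tau$ and $\rho_\varepsilon(\sigma)=\varepsilon^{-1}\rho(\sigma/\varepsilon)$. For a power series $g(z)=\sum g_kz^k$ with real coefficients and $\sum|g_k|\delta^k<\infty$, define
\[
\mathcal K[g]=\sum_{k\ge0}g_k\tau^k\rho_\varepsilon^{(k)} .
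\]
We call $g$ \emph{admissible} if $g_0=1$ and $\sum_{k\ge1}|g_k|\delta^k\le\frac12$.

\begin{lemma}\label{lem:calc}
For $j\in\Z$ and $t\in\R$,
\begin{equation}\label{eq:calc}
\mathcal K[zg]*u=\tau\,\mathcal K[g]*u',\qquad(\mathcal K[e^{jz}g]*u)(t)=(\mathcal K[g]*u)(t+j\tau).
\end{equation}
If $g$ is admissible, then $\mathcal K[g]$ is a probability density, and
\begin{equation}\label{eq:bias}
\tfrac12\rho_\varepsilon\le\mathcal K[g]\le\tfrac32\rho_\varepsilon,\qquad\|(\mathcal K[g]*u)(t)-u(t)\|\le CM\varepsilon .
\end{equation}
If $g$ is holomorphic with $g(0)=1$ and $|g|\le\Gamma_1$ on $|z|\le r$, then $g$ is admissible for $\delta=r/(1+2\Gamma_1)$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:rho}, $|\tau^k\rho_\varepsilon^{(k)}|\le\delta^k\rho_\varepsilon$. So the series may be differentiated and integrated term by term, and the Taylor series of each $\rho_\varepsilon^{(k)}$ converges to it everywhere. Hence $\mathcal K[zg]=\tau\mathcal K[g]'$ and, by rearranging an absolutely convergent double series, $\mathcal K[e^{jz}g]=\mathcal K[g](\cdot+j\tau)$. This gives \eqref{eq:calc}; the integration by parts has no boundary terms, since $u$ grows at most linearly. Next, $\int\mathcal K[g]=g_0$ and $|\mathcal K[g]-g_0\rho_\varepsilon|\le\sum_{k\ge1}|g_k|\delta^k\rho_\varepsilon$. Together with \eqref{eq:ext}, this proves \eqref{eq:bias}. The last claim follows from Cauchy's estimate $|g_k|\le\Gamma_1r^{-k}$.
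\end{proof}

The averaged pair $(\mathcal K[g]*u,\mathcal K[g]*v)$ need not lie in the graph of $A$. To measure the defect, and the error from freezing $f$, we introduce
\begin{align*}
\eta(t)&=\frac12\iint\rho_\varepsilon(t-\sigma)\rho_\varepsilon(t-\sigma')\,\langle u(\sigma)-u(\sigma'),v(\sigma)-v(\sigma')\rangle\,d\sigma\,d\sigma',\\
\gamma_n&=\int\rho_\varepsilon(\sigma)\,\|f(t_n)-f(t_n-\sigma)\|\,d\sigma ,
\end{align*}
and write $\eta_n=\eta(t_n)$. The integrand of $\eta$ is nonnegative almost everywhere, by \eqref{eq:mono} and \eqref{eq:ext}.

\begin{lemma}\label{lem:mono}
Let $g$ be admissible, $\hat Y=(\mathcal K[g]*u)(t_n)$ and $\hat F=(\mathcal K[g]*u')(t_n)$. Whenever $F\in f^n-AY$,
\[
\langle Y-\hat Y,F-\hat F\rangle\le\tfrac94\eta_n+\tfrac32\gamma_n\|Y-\hat Y\| .
\]
\end{lemma}
\begin{proof}
Put $k(\sigma)=\mathcal K[g](t_n-\sigma)$, $V=f^n-F\in AY$, $\hat f=\int kf$ and $\hat V=\int kv=\hat f-\hat F$. Since $k$ is a probability density, \eqref{eq:mono} gives
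\begin{align*}
0&\le\int k(\sigma)\langle Y-u(\sigma),V-v(\sigma)\rangle\,d\sigma\\
&=\langle Y-\hat Y,V-\hat V\rangle+\frac12\iint k(\sigma)k(\sigma')\langle u(\sigma)-u(\sigma'),v(\sigma)-v(\sigma')\rangle\,d\sigma\,d\sigma' .
\end{align*}
By \eqref{eq:bias}, the last term is at most $\frac94\eta_n$. It remains to use $V-\hat V=(f^n-\hat f)-(F-\hat F)$ and $\|f^n-\hat f\|\le\frac32\gamma_n$.
\end{proof}

The defects are summable over the whole half-line.

\begin{lemma}\label{lem:sum}
With an absolute constant $C$,
\[
\tau\sum_{n\ge0}\eta_n\le CM^2\varepsilon^2,\qquad\tau\sum_{n\ge0}\gamma_n\le CM\varepsilon .
\]
\end{lemma}
\begin{proof}
Fix $\sigma,\sigma'$, and let $w(t)=u(t-\sigma)-u(t-\sigma')$ and $h(t)=f(t-\sigma)-f(t-\sigma')$. By \eqref{eq:ext}, both $\sup\|w\|$ and $\int_\R\|h\|\,dt$ are at most $M|\sigma-\sigma'|$. Thus, for every $T>0$,
\[
\int_0^T\langle w(t),v(t-\sigma)-v(t-\sigma')\rangle\,dt=\int_0^T\langle w,h\rangle\,dt+\frac{\|w(0)\|^2-\|w(T)\|^2}2\le\frac32M^2|\sigma-\sigma'|^2 .
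\]
Integration against $\frac12\rho_\varepsilon(\sigma)\rho_\varepsilon(\sigma')$ gives $\int_0^\infty\eta\,dt\le CM^2\varepsilon^2$. Since $|\rho'|\le\rho$ and $\tau\le\varepsilon$, we have $\rho_\varepsilon(t_n-\sigma)\le e\,\rho_\varepsilon(t-\sigma)$ for $t\in[t_n,t_{n+1}]$. Hence $\eta_n\le e^2\eta(t)$ for these $t$, and the first bound follows.

Let $\omega(t)=\Var(f;(-\infty,t])$ and $j=\lceil|\sigma|/\tau\rceil$. Then $\|f(t_n)-f(t_n-\sigma)\|\le\omega(t_{n+j})-\omega(t_{n-j})$, and the sum of these differences over $n$ is at most $2jM$. Therefore $\tau\sum\gamma_n\le2M\int\rho_\varepsilon(\sigma)(|\sigma|+\tau)\,d\sigma\le CM\varepsilon$.
\end{proof}

\subsection{Proofs of the main results}
\begin{proof}[Proof of Proposition \ref{prop:transfer}]
{\bf Step 1} (biased solution). For $n<N$, put $W^n(z)=(I-za^n)^{-1}\one\,G_n(z)$. On $|z|\le r$ we have $|(I-za^n)^{-1}|\le2$. So $G_n$ and the components $W_i^n$ are holomorphic there, equal $1$ at $z=0$, have real Taylor coefficients, and are bounded by $\Gamma_1=2\sqrt s\,\Gamma_0$. Choose $\delta=r/(1+2\Gamma_1)$, so that $\varepsilon=(1+2\Gamma_1)\tau/r$. By Lemma \ref{lem:calc}, all these functions are admissible. Define
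\[
\hat y^n=(\mathcal K[G_n]*u)(t_n),\qquad\hat Y_i^n=(\mathcal K[W_i^n]*u)(t_n),\qquad\hat F_i^n=(\mathcal K[W_i^n]*u')(t_n).
\]
By \eqref{eq:G},
\[
W^n=\one G_n+za^nW^n,\qquad e^zG_{n+1}=G_n+z(b^n)^TW^n .
\]
Applying \eqref{eq:calc} to these identities gives, with no truncation error,
\[
\hat Y^n=\one\hat y^n+\tau a^n\hat F^n,\qquad\hat y^{n+1}=\hat y^n+\tau(b^n)^T\hat F^n .
\]
The biased errors $e^n=y^n-\hat y^n$, $E^n=Y^n-\hat Y^n$ and $\Delta^n=F^n-\hat F^n$ therefore satisfy
\begin{equation}\label{eq:err}
E^n=\one e^n+\tau a^n\Delta^n,\qquad e^{n+1}=e^n+\tau(b^n)^T\Delta^n ,
\end{equation}
and Lemma \ref{lem:mono} shows that
\begin{equation}\label{eq:key}
\langle E_i^n,\Delta_i^n\rangle\le\tfrac94\eta_n+\tfrac32\gamma_n\|E_i^n\|,\qquad1\le i\le s .
\end{equation}

{\bf Step 2} (stage errors). Multiply the first equation of \eqref{eq:err} by $(a^n)^{-1}$ and take the inner product with $D_nE^n$. By (B2) and \eqref{eq:key},
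\[
\alpha_n\|E^n\|^2\le C\big(\|e^n\|+\tau\gamma_n\big)\|E^n\|+C\tau\eta_n .
\]
We multiply by $\alpha_n\le1$ and solve the quadratic inequality for $\alpha_n\|E^n\|$, which gives
\begin{equation}\label{eq:stagebd}
\alpha_n\|E^n\|\le C\big(\|e^n\|+\tau\gamma_n+(\tau\eta_n)^{1/2}\big).
\end{equation}

{\bf Step 3} (summation). Lemma \ref{lem:alg}, \eqref{eq:key}, the bound $b_i^n\le\Gamma\alpha_n$ and \eqref{eq:stagebd} yield
\begin{align*}
\|e^{n+1}\|^2-\|e^n\|^2&\le C\tau\eta_n+C\tau\gamma_n\,\alpha_n\|E^n\|\\
&\le C\big(\tau\eta_n+\tau\gamma_n\|e^n\|+(\tau\gamma_n)^2\big).
\end{align*}
By \eqref{eq:bias}, $\|e^0\|\le CM\varepsilon$. Let $\Theta=\max_{n\le N}\|e^n\|$. Summing over $n$ and using Lemma \ref{lem:sum}, we get $\Theta^2\le CM^2\varepsilon^2+CM\varepsilon\,\Theta$, and hence $\Theta\le CM\varepsilon$. A second use of \eqref{eq:bias} gives $\|u(t_n)-y^n\|\le CM\varepsilon\le CM\tau/r$.
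\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{lem:QP}, Proposition \ref{prop:transfer} applies to QPRK with $r=1/16$ and every $N$. This proves the first bound, and it shows that $\|y^n-u_0\|\le C(n+1)M\tau$.

Let $d_n=\|\bar y^n-y^n\|$. By Lemma \ref{lem:solve} and \eqref{eq:upd}, $\bar y^{n+1}$ differs from the exact step started at $\bar y^n$ by at most $C(n+2)^{-3}(\|\bar y^n-u_0\|+\tau M)$. The exact step is nonexpansive, so
\[
d_{n+1}\le\big(1+C(n+2)^{-3}\big)d_n+C(n+2)^{-2}M\tau,\qquad d_0=0 .
\]
Both coefficient sequences are summable, and thus $d_n\le CM\tau$ for all $n$. Step $n$ uses $l_n$ predictions and $2(l_n+1)$ evaluations of $J$. By Lemma \ref{lem:QP}, $\sum_{n<N}l_n\le N+24\beta^{-1}N\ln(N+1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fixed}]
There is $C_0$ with $|e^{-z}R(z)|\le1+C_0|z|^{p+1}$ for $|z|\le1/(2\Gamma)$. Given $N\ge1$, take $r=N^{-1/(p+1)}/(2\Gamma)$. Then $|G_n(z)|\le(1+C_0/N)^N\le e^{C_0}$ for $|z|\le r$ and $n\le N$. Proposition \ref{prop:transfer} gives the claim at $n=N$.
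\end{proof}

\begin{remark}
We record some consequences of the argument.
\begin{itemize}
\item The numerical forces $F_i^n$, which contain the Lagrange multipliers when $A=L+N_K$, are never estimated. They enter only through \eqref{eq:key}, which takes the place of the projection inequality of \cite{TC}.
\item Only the order of the stability function matters in Theorem \ref{thm:fixed}. The stage order and the nonlinear order conditions play no role. The implicit midpoint rule has order $2/3$, the $s$-stage Gauss method $2s/(2s+1)$, and the $s$-stage Radau methods $(2s-1)/(2s)$.
\item The values $y^n$ and $\bar y^n$ may leave $\overline{\dom A}$. Projecting the output onto this closed convex set restores the constraint and does not increase the error, because $u(t_n)$ belongs to it.
\end{itemize}
\end{remark}

\section{Different predictors and data}\label{sec:other}
The same argument applies to multistep predictors. We treat BDF2, which needs one prediction and one correction per step: $y^{-1}=y^0=u_0$ and
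\begin{equation}\label{eq:BDF}
\tilde y^{n+1}=\tfrac43y^n-\tfrac13y^{n-1}+\tfrac23\tau f^{n+1},\qquad y^{n+1}=\big(I+\tfrac23\tau A\big)^{-1}\tilde y^{n+1}.
\end{equation}

\begin{theorem}\label{thm:BDF}
Under (A), scheme \eqref{eq:BDF} satisfies $\|u(t_n)-y^n\|\le CM\,t_n^{1/3}\tau^{2/3}$ for all $\tau>0$ and $n\ge1$, with an absolute constant $C$.
\end{theorem}
\begin{proof}
The scheme reads $3y^{n+1}-4y^n+y^{n-1}=2\tau F^{n+1}$ with $F^{n+1}\in f^{n+1}-Ay^{n+1}$. The function
\[
R(z)=\frac{2+\sqrt{1+2z}}{3-2z}=e^z+O(z^3)
\]
is holomorphic and nonzero on $|z|\le1/4$, and it solves $(3-2z)R^2-4R+1=0$. Fix $N\ge1$ and put $G_n=(e^{-z}R)^n$ for $-1\le n\le N$. These functions are bounded by an absolute constant on $|z|\le\frac14N^{-1/3}$. By Lemma \ref{lem:calc}, they are admissible for some $\delta$ with $\varepsilon=\tau/\delta\le C\tau N^{1/3}$.

Let $\hat y^n=(\mathcal K[G_n]*u)(t_n)$ and $\hat F^n=(\mathcal K[G_n]*u')(t_n)$. From $(3-2z)G_{n+1}-4e^{-z}G_n+e^{-2z}G_{n-1}=0$ and \eqref{eq:calc}, the errors $e^n=y^n-\hat y^n$ satisfy
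\[
3e^{n+1}-4e^n+e^{n-1}=2\tau(F^{n+1}-\hat F^{n+1}).
\]
With $\mathcal E^n=\|e^n\|^2+\|2e^n-e^{n-1}\|^2$, we have the standard identity
\[
2\langle3e^{n+1}-4e^n+e^{n-1},e^{n+1}\rangle=\mathcal E^{n+1}-\mathcal E^n+\|e^{n+1}-2e^n+e^{n-1}\|^2 .
\]
Lemma \ref{lem:mono} now gives $\mathcal E^{n+1}-\mathcal E^n\le9\tau\eta_{n+1}+6\tau\gamma_{n+1}\|e^{n+1}\|$. Since $u(t_{-1})=u(t_0)=u_0$, \eqref{eq:bias} shows that $\mathcal E^0\le CM^2\varepsilon^2$. By Lemma \ref{lem:sum}, $\Theta=\max_{n\le N}\|e^n\|$ satisfies $\Theta^2\le CM^2\varepsilon^2+CM\varepsilon\,\Theta$. Hence $\Theta\le CM\varepsilon$, and \eqref{eq:bias} gives $\|u(t_N)-y^N\|\le CM\tau N^{1/3}$.
\end{proof}

For initial data outside $\dom A$, we obtain a product formula for the semigroup that converges uniformly on $[0,\infty)$.

\begin{corollary}\label{cor:rough}
Let $f=0$ and $u_0\in\overline{\dom A}$. Then
\[
\|S(t_n)u_0-y^n\|\le C\,\|u_0-(I+\lambda A)^{-1}u_0\|,\qquad n\ge1,
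\]
with $\lambda=\tau$ for QPRK, and with $\lambda=\tau n^{1/(p+1)}$ for the methods of Theorem \ref{thm:fixed}. In particular, for QPRK, $\sup_n\|S(t_n)u_0-y^n\|\to0$ as $\tau\to0$.
\end{corollary}
\begin{proof}
The datum $u_\lambda=(I+\lambda A)^{-1}u_0$ satisfies (A) with $M=\|u_0-u_\lambda\|/\lambda$. Both $S(t_n)$ and the scheme are nonexpansive, so replacing $u_0$ by $u_\lambda$ changes the error by at most $2\|u_0-u_\lambda\|$. Apply Theorem \ref{thm:main} or \ref{thm:fixed}. Finally, $u_\lambda\to u_0$ as $\lambda\to0$ for $u_0\in\overline{\dom A}$ \cite{Brezis}.
\end{proof}

\section{Examples and lower bounds}\label{sec:example}

\subsection{Methods with fixed coefficients}
The classical linear example shows that Theorem \ref{thm:fixed} is sharp.

\begin{example}
Suppose that $R(z)=e^z+\kappa z^{p+1}+O(z^{p+2})$ with $\kappa\ne0$. Let $H=\mathbb C\simeq\R^2$, $f=0$, $u_0=1$ and $Aw=-i\omega w$, where $\omega\tau=(|\kappa|n)^{-1/(p+1)}$. Then $M=\omega$ and $|u(t_n)-y^n|=|G_n(i\omega\tau)-1|$. As $n\to\infty$, this tends to $|e^\zeta-1|>\frac12$, where $\zeta=\operatorname{sgn}(\kappa)\,i^{p+1}$. So for large $n$ the error is at least $\frac12=\frac12M\tau(|\kappa|n)^{1/(p+1)}$.
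\end{example}

For these methods the worst nonlinear problem is thus no harder than the worst linear one, up to a constant. A rational function approximates $e^z$ only to finite order, so fixed coefficients cannot give the bound of Theorem \ref{thm:main}.

\subsection{Arbitrary algorithms}
Consider a deterministic algorithm that approximates $u(T)$ and learns about $A$ only through $m$ values $(I+\lambda_jA)^{-1}w_j$. The parameters $\lambda_j>0$ and the points $w_j$ may be chosen adaptively. The following bound adapts the argument for quadrature of monotone functions, which goes back to Kiefer \cite{Kiefer}.

\begin{theorem}\label{thm:lower}
Let $H=\R$, $f=0$, $u_0=0$ and $M,T>0$. For every such algorithm there is a continuous nondecreasing function $A$ with $|A(0)|=M$ for which the error at time $T$ is at least
\[
\frac{MT}{240\,(m+1)} .
\]
The same holds for $N$ steps of any method \eqref{eq:RK} satisfying (B), with $m=sN$.
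\end{theorem}
\begin{proof}
Run the algorithm on $A_0(x)=x/T-M$, whose solution is $u(t)=MT(1-e^{-t/T})$. Let $\Xi$ consist of $0$, $MT/2$ and the $m$ resolvent values (or stage values) produced. Put $\phi(x)=\operatorname{dist}(x,\Xi)/T$ on $[0,MT/2]$ and $\phi=0$ elsewhere. Then $A_1=A_0-\phi$ is continuous and nondecreasing, and it agrees with $A_0$ on $\Xi$. Resolvent values and stage values are unique, so the algorithm takes the same steps and returns the same output for $A_1$.

The set $\Xi$ cuts $[0,MT/2]$ into at most $m+1$ intervals, of lengths $\ell_j$. Hence
\[
\int\phi\,dx=\frac1{4T}\sum_j\ell_j^2\ge\frac{M^2T}{16(m+1)} .
\]
On this interval $M/2\le-A_0\le-A_1\le M$. The solution $u$ reaches $MT/2$ at time $T\ln2$. The solution $u_1$ for $A_1$ arrives earlier, by
\[
\theta=\int_0^{MT/2}\Big(\frac1{|A_0|}-\frac1{|A_1|}\Big)dx\ge\frac1{M^2}\int\phi\,dx\ge\frac T{16(m+1)},\qquad\theta<T .
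\]
Beyond $MT/2$ the two equations coincide, so $u_1(T)-u(T)=u(T+\theta)-u(T)\ge e^{-2}M\theta$. The common output misses one of these two values by at least half of this amount, and $32e^2<240$.
\end{proof}

Take $L=0$ and $\tau=T/N$ in Theorem \ref{thm:main}, with $N$ proportional to $m/\ln m$. We conclude that, for large $m$, the least worst-case error attainable with $m$ resolvent evaluations lies between $cMT/m$ and $CMT\ln m/m$, with absolute constants $c,C>0$. The bound given by \eqref{eq:CL} is $CMT/\sqrt m$.

\section{Conclusion}\label{sec:conclusion}
For evolution equations with a general maximal monotone operator in Hilbert space and data in its domain, the optimal order of time stepping with a fixed number of stages is one. QPRK attains it uniformly in time, and the classical algebraically stable methods converge with the same sharp orders as for linear semigroups. The proofs compare the numerical solution with a biased exact solution, for which the correction step is contractive up to a summable defect. We have not determined whether the factor $\ln m$ in the count of resolvent evaluations is necessary, and we have not optimized the constants. Lemma \ref{lem:mono} uses the bilinearity of the inner product, so our results do not cover accretive operators in Banach spaces.

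\section*{Appendix}
We prove Lemma \ref{lem:rho}. Let $h(\sigma)=(1+\sigma^2)^{-2}$. The inequality $1+(x+y)^2\le2(1+x^2)(1+y^2)$ gives
\begin{equation*}
\tfrac14h(\sigma)h(\sigma')\le h(\sigma-\sigma')\le4h(\sigma)/h(\sigma'). \tag{$*$}
\end{equation*}
Take a nonzero Schwartz function $\psi$ with compactly supported Fourier transform, and set $\rho_0=|\psi|^2*h$. This function is smooth with integrable derivatives, and $(*)$ shows that $C^{-1}h\le\rho_0\le Ch$. Its Fourier transform has compact support, so $\rho_0=\chi*\rho_0$ for some Schwartz function $\chi$. By $(*)$ again, there is $\Lambda>0$ with $|\chi'|*\rho_0\le\Lambda\rho_0$. Since $\rho_0^{(k+1)}=\chi'*\rho_0^{(k)}$, induction gives $|\rho_0^{(k)}|\le\Lambda^k\rho_0$ for all $k$. The function $\rho_0(\cdot/\Lambda)$, divided by its integral, has the required properties. $\hfill\Box$

\end{document}
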